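\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Qq}{\mathcal{Q}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Zz}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cov}{\nabla_{\!\tau}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Collapse of a soliton for energy-critical cubic equations]
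{Finite time collapse of a soliton for the energy-critical cubic Schr\"odinger and half-wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35B44, 35Q55, 35R11, 37K40}
\keywords{type II blow-up; soliton; effective dynamics; half-wave equation; fractional Schr\"odinger equation}

\begin{abstract}
We study the focusing energy-critical cubic equations
\[ i\partial_tu=|D|^{d/2}u-|u|^2u,\qquad x\in\R^d,\quad 1\le d\le4. \]
They include the Schr\"odinger equation on $\R^4$, the half-wave equation on $\R^2$ and a Majda--McLaughlin--Tabak model on $\R$. In each case we construct smooth compactly supported data whose solution blows up at a finite time $T$ while its energy norm stays bounded. The solution concentrates one copy of the ground state, with amplitude asymptotic to a constant times $|\log(T-t)|^2/(T-t)$. No spectral assumption is made.
\end{abstract}

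\maketitle

\section{Introduction}

A smooth solution of an energy-critical dispersive equation may break down with bounded energy norm, by squeezing a fixed amount of energy into a point. This is called \emph{type II blow-up}. We ask whether it occurs for the cubic equations
\begin{equation}\label{NLS}
i\partial_tu=Hu-|u|^2u,\qquad H=|D|^{\alpha},\quad\alpha=\frac d2,\qquad(t,x)\in\R\times\R^d,
\end{equation}
where $D=-i\nabla$ and $1\le d\le4$. For $d=4$ this is the cubic Schr\"odinger equation. For $d=2$ it is the cubic half-wave equation. For $d=1$ it has the dispersion relation of deep water waves, and is a focusing member of the family introduced by Majda, McLaughlin and Tabak \cite{MMT}.

All functions below are radial, which means even if $d=1$. We use the symplectic form and the real scalar product
\[ \omega(f,g)=\im\int f\bar g\,dx,\qquad\jb{f,g}=\re\int f\bar g\,dx. \]
The Hamiltonian of \eqref{NLS} is $\frac12\jb{Hu,u}-\frac14\int|u|^4$. The energy space is $\dot H^{d/4}\subset L^4$, and its norm is invariant under the scaling of the equation.

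We need only the elementary local theory, which rests on the algebra property of $H^k$ for $k>d/2$. A datum in $\bigcap_kH^k$ has a unique maximal solution, smooth in time with values in every $H^k$. It depends continuously on the datum, and it can be continued as long as $\|u(t)\|_{L^\infty}$ stays bounded.

\begin{definition}
The soliton, or ground state, of \eqref{NLS} is the stationary solution
\[ W(x)=c_d(1+|x|^2)^{-d/4},\qquad c_d^2=2^{d/2}\frac{\Gamma(3d/4)}{\Gamma(d/4)},\qquad HW=W^3. \]
\end{definition}

Notice that $W$ just fails to belong to $L^2$. Our main result is that a small smooth perturbation can make $W$ collapse in finite time.

\begin{theorem}\label{main}
Let $1\le d\le4$ and $\eps>0$. There is a radial $u_0\in C_c^\infty(\R^d)$, with $\|u_0-W\|_{\dot H^{d/4}}<\eps$, whose solution of \eqref{NLS} has a finite maximal time of existence $T$. Moreover, there are $C^1$ functions $\lambda>0$ and $\gamma$ on $[0,T)$, and a function $u^*$ with $\|u^*\|_{\dot H^{d/4}}<\eps$, such that as $t\to T$
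\begin{equation}\label{bubble}
u(t)-\frac{e^{i\gamma(t)}}{\lambda(t)}W\Big(\frac{\cdot}{\lambda(t)^{4/d}}\Big)\longrightarrow u^*\quad\text{in }\dot H^{d/4},
\end{equation}
and, for some $\zeta^*\in\C\setminus\{0\}$,
\begin{equation}\label{rate}
\lambda(t)e^{i\gamma(t)}=\big(\zeta^*+o(1)\big)\frac{T-t}{|\log(T-t)|^2}.
\end{equation}
In particular, $u$ is bounded in $H^{d/4}$ on $[0,T)$, and $\|u(t)\|_{L^\infty}\sim c_d/\lambda(t)$.
\end{theorem}

For $d=4$, the virial argument of Glassey \cite{Gl} gives blow-up, but does not describe the singularity. The radial dynamics at energies up to that of $W$ were determined by Kenig and Merle \cite{KM} and by Duyckaerts and Merle \cite{DM}. In other dimensions, solutions of the energy-critical Schr\"odinger equation which concentrate in infinite time were built by Ortoleva and Perelman \cite{OP} and by Jendrej \cite{Je}. Schmid \cite{Sc} obtained finite time concentration for the quintic equation on $\R^3$, and Krieger and Schmid \cite{KS} for the Zakharov system on $\R^4$. These last two constructions go backwards from the singularity, as in \cite{KST}, and give solutions of finite regularity.

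Type II blow-up from smooth data is known for the wave and heat equations on $\R^4$, by work of Hillairet and Rapha\"el \cite{HR} and of Schweyer \cite{Sw}. The closest result to ours is that of Merle, Rapha\"el and Rodnianski \cite{MRR} on Schr\"odinger maps, where the rate \eqref{rate} also appears. To our knowledge, the corresponding problem for the energy-critical Schr\"odinger equation was open.

Less is known when $H$ is nonlocal. The virial argument of Boulenger, Himmelsbach and Lenzmann \cite{BHL} needs $d\ge2$ and dispersion of order greater than one, so it reaches $d=3$ but not $d=1,2$. For mass-supercritical half-wave equations, virial identities give norm growth without deciding whether the lifespan is finite \cite{BGV}. The blow-up results \cite{KLR,Pa} concern the mass-critical half-wave equation. For numerical evidence in dimension one, see \cite{KSM}. For $d=1$ and $d=2$ we know of no earlier proof that a smooth solution of \eqref{NLS} can develop a singularity of any kind in finite time.

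Our starting point is the scheme that Pocovnicu \cite{Po}, following Holmer and Zworski \cite{HZ}, applied to a Szeg\H{o} soliton in a small Toeplitz potential. The solitons form the orbit of a conformally symplectic group action. A symplectic projection onto this orbit gives the \emph{effective dynamics} of the parameters. The remainder is controlled, on successive time intervals, by the quadratic form of the linearized operator
\begin{equation}\label{defL}
\Ll f=Hf-Vf,\qquad Vf=W^2(2f+\bar f).
\end{equation}
In our problem, the slowly varying part of the solution itself plays the role of the small potential.

Three changes are needed to follow the soliton until it collapses. First, the symplectic form diverges on the orbit of $W$. We truncate it, as is done in \cite{MRR}, and the divergence produces the logarithm in \eqref{rate}. Second, the remainder does not tend to zero in the energy space. We therefore apply the quadratic form to the transversal part of $\partial_tu$. This replaces the higher order energies and the corrected profiles of \cite{MRR}.

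Third, in \cite{Po} each time interval costs a fixed factor, whereas we can afford only a factor close to one. The loss comes from compact quadratic forms, and we remove it by averaging in time with the RAGE theorem. This is in the spirit of the gapless adiabatic theorem \cite{AE}. Averaging fails on embedded eigenvalues of the linearized flow, and we do not know whether any exist. We show that there are finitely many, and that they behave as unstable directions during the collapse. All unstable directions are then handled by Brouwer's theorem, as in \cite{CMM}. In particular, we do not claim that the blow-up is stable.

Section 2 introduces the manifold of solitons and the function spaces. Section 3 computes the truncated symplectic form and the effective dynamics. In Section 4 we decompose the solution and derive the equations for its components. Section 5 contains the linear theory, and Section 6 the bootstrap estimates. In Section 7 we choose the initial data and prove Theorem \ref{main}.

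\section{Manifold of solitons}

We write $\|f\|_k=\|H^{k/2}f\|_{L^2}$. Let $E_{\pm1}$ be the space of radial elements of $\dot H^{\pm d/4}$, regarded as a real Hilbert space, and let $\Dd=\{f\in E_1:\|f\|_3<\infty\}$. The forms $\omega$ and $\jb{\cdot,\cdot}$ pair $E_1$ with $E_{-1}$. For $y\in\C$ we write $y=y_1+iy_2$. Set
\[ \Cc(f,g,h)=2(fg\bar h+f\bar gh+\bar fgh),\qquad\Qq(f,g,h,k)=\jb{\Cc(f,g,h),k}, \]
and $\Tt=\Qq(W,\cdot,\cdot,\cdot)$. These forms are symmetric and real multilinear. We have $|u|^2u=\frac16\Cc(u,u,u)$ and $V=\frac12\Cc(W,W,\cdot)$.

The multiplicative group $\C\setminus\{0\}$ acts by
\[ (\zeta\cdot f)(x)=\frac{e^{i\gamma}}{\lambda}f\Big(\frac{x}{\lambda^{2/\alpha}}\Big),\qquad\zeta=\lambda e^{i\gamma}. \]
The action preserves $\|\cdot\|_1$ and $\Qq$, and satisfies
\begin{equation}\label{action}
\begin{gathered}
\omega(\zeta\cdot f,\zeta\cdot g)=\lambda^2\omega(f,g),\qquad H(\zeta\cdot f)=\lambda^{-2}\,\zeta\cdot Hf,\\
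\Cc(\zeta\cdot f,\zeta\cdot g,\zeta\cdot h)=\lambda^{-2}\,\zeta\cdot\Cc(f,g,h).
\end{gathered}
\end{equation}
Its generators are
\[ X_y=y_1\Lambda+iy_2,\qquad\Lambda=-1-\frac2\alpha\,x\cdot\nabla,\qquad y\in\C. \]

\begin{definition}
The manifold of solitons is $M=\{\zeta\cdot W:\zeta\ne0\}$. Its tangent space at $W$ consists of the functions $\phi_y=X_yW$, $y\in\C$. We also set
\[ \psi_{y,y'}=X_y\phi_{y'}-\phi_{yy'}. \]
\end{definition}

A \emph{symbol of order $n$} is a smooth function $S$ with $|\partial^kS|\lesssim\jb x^{n-|k|}$ for all $k$. The operator $X_y$ multiplies $|x|^{-\alpha}$ by $y$. Hence $\phi_y$ is a symbol of order $-\alpha$ with $\phi_y\sim c_d\,y|x|^{-\alpha}$ at infinity, and $\psi_{y,y'}$ is a symbol of order $-\alpha-2$. Thus
\begin{equation}\label{tails}
\phi_y\in\Dd\setminus E_{-1}\quad(y\ne0),\qquad\psi_{y,y'}\in\Dd\cap E_{-1},\qquad|\psi_{y,y'}|\lesssim|y||y'|W^2.
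\end{equation}
Here we used $E_1\cap E_{-1}\subset L^2$ and $L^{4/3}\subset E_{-1}$. Note that $W\in L^q$ exactly when $q>2$.

Put $B(f,g)=\jb{\Ll f,g}$ and $\A=-i\Ll$. Then
\begin{equation}\label{BA}
\omega(f,\A g)=B(f,g),\qquad B(if,g)=\jb{f,\A g}.
\end{equation}
Differentiating the stationary equation once and twice along $M$ gives
\begin{equation}\label{kernel}
\Ll\phi_y=0,\qquad\Ll\psi_{y,y'}=\Cc(W,\phi_y,\phi_{y'}),
\end{equation}
and an integration by parts gives
\begin{equation}\label{intV}
\int V\phi_y\,dx=y\int W^3dx.
\end{equation}
The invariance of $\|\cdot\|_1$ and $\Qq$ yields
\begin{equation}\label{BX}
B(X_yf,g)+B(f,X_yg)=\Tt(\phi_y,f,g).
\end{equation}
If $g,\Lambda g\in E_1$, we use \eqref{BX} to define $B(X_yf,g)$ for all $f\in E_1$.

We shall need three more norms:
\[ \|f\|_\sharp=\|f\|_{\dot B^{d/2}_{2,1}},\qquad[f]=|f(0)|+\|f\|_3,\qquad|f|_*=\|W^{2/3}f\|_{L^2}. \]
Hardy's inequality, interpolation and the paraproduct estimates \cite[Chapter 2]{BCD} give
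\begin{equation}\label{products}
\begin{gathered}
\|Sf\|_{-1}\lesssim\|f\|_1\quad\text{if }|S|\lesssim W,\qquad\|fg\|_1\lesssim\|f\|_\sharp\|g\|_1,\\
\|f\|_{L^\infty}\lesssim\|f\|_\sharp\lesssim\|f\|_1^{1/2}\|f\|_3^{1/2}.
\end{gathered}
\end{equation}
Since $W^{2/3}\in L^4$, the map $f\mapsto W^{2/3}f$ is compact from $E_1$ to $L^2$. It follows that $V:E_1\to E_{-1}$ is compact. Also, $V$ is bounded on $E_1$.

\begin{lemma}\label{weighted}
If $S$ is a symbol of order $-\alpha$ and $w\in\Dd$, then $\|S\,(w-w(0))\|_1\lesssim\|w\|_3$. In particular, $\|Sw\|_1\lesssim[w]$.
\end{lemma}

\begin{proof}
The frequencies $|\xi|\gtrsim1$ of $w$ are handled by \eqref{products}. Let $w_N$ be the Littlewood--Paley piece at a frequency $N\le1$, and put $n_N=\|w_N\|_3$ and $f_N=S\,(w_N-w_N(0))$. Then
\[ N^{-\alpha/2}f_N(\cdot/N)=\tilde S\,(\tilde w-\tilde w(0)), \]
where $\tilde S=N^{-\alpha}S(\cdot/N)$ satisfies $|\partial^k\tilde S|\lesssim|x|^{-\alpha-|k|}$, and $\tilde w=N^{\alpha/2}w_N(\cdot/N)$ is $O(n_N)$ in every $H^k$.

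Since $\tilde w$ is even, the derivatives of order $k$ of this product are $O(n_N|x|^{2-\alpha-k})$ for $|x|\le2$. For $|x|\ge1$ the product is the sum of an $H^k$ function and a symbol of order $-\alpha$, both of size $n_N$. Summing over dyadic annuli, we see that it is $O(n_N)$ in $\dot H^s$ for $0<s<2$. Thus $\|f_N\|_{\dot H^s}\lesssim n_NN^{s-\alpha/2}$ for $s$ on both sides of $\alpha/2$. Schur's test gives $\|\sum f_N\|_1^2\lesssim\sum n_N^2$.
\end{proof}

\section{Effective dynamics}

The restriction of $\omega$ to $T_WM$ diverges logarithmically. We regularize it by removing the low frequencies. For $0<s\le1$, set
\[ \phi_y^s=H(H+s)^{-1}\phi_y,\qquad\Omega_0=\frac{c_d^2\,|\mathbb S^{d-1}|}{\alpha}. \]

\begin{lemma}\label{trunc}
We have
\begin{equation}\label{truncbounds}
\|\phi_y^s-\phi_y\|_1\lesssim s^{1/2}|y|,\qquad\|\phi_y^s\|_{-1}+\|\Lambda\phi_y^s\|_{-1}\lesssim s^{-1/2}|y|.
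\end{equation}
Moreover, $\omega(\phi_y,\phi_{y'}^s)=\Omega(s)\im(y\overline{y'})$, where
\begin{equation}\label{Omega}
\Omega(s)=\Omega_0|\log s|+\mathrm{const}+o(1)\qquad\text{as }s\to0.
\end{equation}
\end{lemma}

\begin{proof}
We use the unitary Fourier transform, which fixes $|x|^{-d/2}$. Then $W=(2\pi)^{-d/2}|x|^{-\alpha}*W^3$, and letting $|x|\to\infty$ gives $\widehat{W^3}(0)=c_d$. Put $\mu=|\xi|^\alpha$, so that $d\xi=\alpha^{-1}|\mathbb S^{d-1}|\,\mu\,d\mu$ on radial functions.

By \eqref{kernel}, $\hat\phi_y=\mu^{-1}\widehat{V\phi_y}$. The function $\widehat{V\phi_y}$ is H\"older continuous, decays rapidly, and equals $c_d\,y$ at the origin by \eqref{intV}. The first two bounds in \eqref{truncbounds} follow from $\int_0^\infty(\mu+s)^{-2}d\mu=s^{-1}$. For the third, use $\Lambda\phi_y=\phi_y+\psi_{1,y}$, and note that the commutator of $\Lambda$ with $H(H+s)^{-1}$ is a multiple of $sH(H+s)^{-2}$.

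Since $\phi_y=y_1\Lambda W+iy_2W$, the formula for $\omega$ holds with
\[ \Omega(s)=\frac{|\mathbb S^{d-1}|}{\alpha}\int_0^\infty\widehat{W^3}\;\widehat{V\phi_1}\,\frac{d\mu}{\mu+s}. \]
This gives \eqref{Omega}.
\end{proof}

We fix $s_*<1$ such that $\Omega(s)\simeq|\log s|$ for $s\le s_*$. The next identity measures the flux of $\omega$ through spatial infinity.

\begin{lemma}\label{flux}
For $b,y\in\C$,
\[ \omega(\psi_{b,b},\phi_y)+\omega(\phi_b,\psi_{b,y})=-2\Omega_0\,b_1\im(b\bar y). \]
\end{lemma}

\begin{proof}
Let $\omega_R$ be $\omega$ with the integral restricted to $|x|<R$. Integrating by parts, we find as $R\to\infty$
\[ \omega_R(X_b\phi_b,\phi_y)+\omega_R(\phi_b,X_b\phi_y)=2b_1\omega_R(\phi_b,\phi_y)-2\Omega_0b_1\im(b\bar y)+o(1). \]
On the other hand, $\omega_R(\phi_y,\phi_{y'})=\im(y\overline{y'})\int_{|x|<R}W\Lambda W$. Hence
\[ \omega_R(\phi_{b^2},\phi_y)+\omega_R(\phi_b,\phi_{by})=2b_1\omega_R(\phi_b,\phi_y). \]
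Subtract the two identities and let $R\to\infty$.
\end{proof}

Let $\tau$ be the time variable with $d\tau=\lambda^{-2}dt$, and let $L=|\log\lambda|$, where $\lambda<1$. The two lemmas will lead to the effective dynamics
\begin{equation}\label{effective}
\zeta_\tau=b\zeta,\qquad b_\tau=|b|^2+\frac{2b_1b}{L}.
\end{equation}
This system conserves $bL^2/\bar\zeta=L^2\,d\zeta/dt$. Thus $\zeta$ moves along a straight line with speed proportional to $L^{-2}$. If the line is aimed at the origin, $\zeta$ reaches it in finite time, at the rate \eqref{rate}. The rigorous form of \eqref{effective} is Lemma \ref{law}.

\section{Reparametrized evolution}

Let $\mathcal S_0$ be the space of radial functions whose Fourier transform belongs to $C_c^\infty(\R^d\setminus\{0\})$. Take $\Psi_1,\Psi_2\in\mathcal S_0$ such that the map
\[ \ell(f)=\omega(f,\Psi_1)+i\,\omega(f,\Psi_2) \]
satisfies $\ell(\phi_y)=y$ for all $y$. A further condition on $\ell$ is imposed in Section 5.

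The map $\zeta\mapsto\ell(\zeta^{-1}\cdot u-W)$ is smooth, and its differential at $\zeta=1$, $u=W$ is $-\mathrm{Id}$. By the implicit function theorem, a smooth solution which starts near $M$ can be written
\begin{equation}\label{decomp}
u=\zeta\cdot(W+w),\qquad\ell(w)=0,
\end{equation}
as long as $\|w\|_1$ stays below a fixed constant. The parameter $\zeta$ is smooth in time and depends continuously on the datum. We define
\begin{equation}\label{defs}
p=\frac{\zeta_\tau}{\zeta},\qquad v=\lambda^2\,(\zeta^{-1}\cdot\partial_tu),\qquad b=\ell(v),\qquad r=v-\phi_b.
\end{equation}
Thus $\ell(r)=0$, and $r$ is the part of the velocity transversal to $M$.

It is convenient to use the derivative
\[ \cov f=\zeta^{-1}\cdot\partial_\tau(\zeta\cdot f)=\partial_\tau f+X_pf. \]
The functions $\zeta\cdot w$ and $\zeta\cdot r$ are smooth in time with values in $\Dd$, so $\cov w$ and $\cov r$ are defined without any weighted estimate. The invariant forms $\|\cdot\|_1^2$ and $\Qq$ obey the Leibniz rule for $\cov$, while \eqref{action} gives
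\begin{equation}\label{leibniz}
\partial_\tau\,\omega(f,g)=\omega(\cov f,g)+\omega(f,\cov g)-2p_1\omega(f,g).
\end{equation}

\begin{proposition}\label{equations}
Let $\Nn(w)=\frac12\Cc(W,w,w)+|w|^2w$. Then
\begin{gather}
\Ll w=i\phi_b+ir+\Nn(w),\label{elliptic}\\
\cov w=r+\phi_{b-p},\qquad b-p=\ell(X_pw),\label{eqw}\\
\cov r=2p_1r+\A r+i\,\Cc(W,w,r)-\phi_m+F+G,\label{eqr}
\end{gather}
where
\[ m=b_\tau-\bar pb,\qquad F=-\psi_{b,b}+i\,\Cc(W,w,\phi_b),\qquad G=\psi_{b-p,b}+\tfrac i2\Cc(w,w,v). \]
\end{proposition}

\begin{proof}
By \eqref{NLS} and \eqref{action}, $v=-i(\Ll w-\Nn(w))$, which is \eqref{elliptic}. Next, $v=\cov(W+w)$ and $\cov W=\phi_p$. This gives the first identity in \eqref{eqw}, and applying $\ell$ gives the second. Differentiating \eqref{NLS} in time, we obtain
\[ \cov v=2p_1v+\A v+i\,\Cc(W,w,v)+\tfrac i2\Cc(w,w,v). \]
Subtract $\cov\phi_b=\phi_{b_\tau}+\phi_{pb}+\psi_{p,b}$, and use $\A\phi_b=0$ and $p-2p_1=-\bar p$.
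\end{proof}

\begin{lemma}\label{force}
For all $y\in\C$,
\[ \omega(F,\phi_y)=2\Omega_0b_1\im(b\bar y)+\omega(\psi_{b,y},r)+\jb{\psi_{b,y},\Nn(w)}. \]
\end{lemma}

\begin{proof}
By \eqref{kernel},
\[ \omega(i\,\Cc(W,w,\phi_b),\phi_y)=\Tt(w,\phi_b,\phi_y)=\jb{\psi_{b,y},\Ll w}. \]
Insert \eqref{elliptic} and apply Lemma \ref{flux}.
\end{proof}

\section{Coerciveness of the linearized operator $\Ll$}

For real $f,g$ we have $\Ll(f+ig)=\Ll_+f+i\Ll_-g$, where $\Ll_+=H-3W^2$ and $\Ll_-=H-W^2$. The only spectral information we import is the following consequence of the stereographic projection.

\begin{theorem}[\cite{Li,CFW}]\label{sphere}
The eigenfunctions of $Hf=\kappa W^2f$ form an orthogonal basis of $\dot H^{d/4}(\R^d)$. They are the products of $W$ with the spherical harmonics on $\mathbb S^d$, and degree $n$ corresponds to
\[ \kappa_n=\frac{\Gamma(n+3d/4)\,\Gamma(d/4)}{\Gamma(n+d/4)\,\Gamma(3d/4)}. \]
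\end{theorem}

Thus $\kappa_0=1$, $\kappa_1=3$ and $\kappa_n>3$ for $n\ge2$. The radial eigenfunctions for $n=0,1$ are $W$ and $\Lambda W$. Consequently $\Ll:E_1\to E_{-1}$ is a symmetric Fredholm operator with kernel $T_WM$, and $B$ has exactly one negative direction. The operator $\A$, with domain $\Dd$, is a bounded perturbation of $-iH$. It generates a group on $E_1$ which preserves $B$.

The next lemma is proved in \cite{DM} for $d=4$.

\begin{lemma}\label{realmodes}
There are $\nu>0$ and $\Y_\pm\in\Dd$ such that $\A\Y_\pm=\pm\nu\Y_\pm$, $B(\Y_\pm,\Y_\pm)=0$ and $B(\Y_+,\Y_-)\ne0$.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the space of real $g\in\Dd$ with $\int gW^3=0$. On $\mathcal G$ we have $\jb{\Ll_-g,g}\simeq\|g\|_1^2$. The image $\Ll_-\mathcal G$ consists of the real $f\in E_1\cap E_{-1}$ with $\jb{f,W}=0$. It is dense among the real elements of $E_1$, because $W\notin E_{-1}$. Since $\jb{\Ll_+W,W}<0$, we have
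\[ -\nu^2:=\inf\big\{\jb{\Ll_+f,f}:\ f=\Ll_-g,\ g\in\mathcal G,\ \jb{\Ll_-g,g}\le1\big\}<0. \]
For such $f$ we have $\int W^2f^2\lesssim\|f\|_1\|f\|_{-1}\lesssim\|f\|_1$. So the infimum is finite, minimizing sequences are bounded, and a minimizer exists by weak lower semicontinuity.

For a minimizer, $\Ll_+f+\nu^2g$ annihilates $\Ll_-\mathcal G$, so it is a multiple of $W$. After adding a multiple of $W$ to $g$, we get $\Ll_+f=-\nu^2g$, $\Ll_-g=f$ and $\jb{\Ll_-g,g}=1$. Take $\Y_\pm=f\pm i\nu g$. Then $B(\Y_\pm,\Y_\pm)=0$ and $B(\Y_+,\Y_-)=-2\nu^2$.
\end{proof}

The plane spanned by $\Y_\pm$ contains the negative direction of $B$. Hence $B$ is nonnegative on the $B$-orthogonal complement of this plane, and coercive there modulo $T_WM$.

Let $\Zz$ be the span of the spaces $\ker(\A^2+\mu^2)$, $\mu>0$. It accounts for the embedded eigenvalues, and may be trivial. It is $B$-orthogonal to $\Y_\pm$. It lies in the range of $\A$, hence in $E_{-1}\cap E_1\subset L^2$. By \eqref{tails}, $B$ is positive definite on $\Zz$.

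\begin{lemma}\label{embedded}
If $f\in\Zz$ or $f=\Y_\pm$, then $\Lambda f\in E_1$. For $f\in\Zz$ and $y\in\C$,
\begin{equation}\label{virial}
\omega(X_y\A f,f)+\omega(X_yf,\A f)=2B(X_yf,f)-2y_1B(f,f).
\end{equation}
The space $\Zz$ is finite dimensional.
\end{lemma}

\begin{proof}
Complexify $\A$ by treating $f$ and $\bar f$ as independent. An eigenfunction with eigenvalue $-i\mu\ne0$ is a pair $h_\pm\in L^2$ such that
\[ (H\mp\mu)h_\pm=g_\pm:=W^2(2h_\pm+h_\mp). \]
By iteration, $h_\pm$ and $\jb x^dg_\pm$ belong to every $H^k$. The multipliers $(|\xi|^\alpha\mp\mu)^{-1}$ and their images under $\xi\cdot\nabla_\xi$ are bounded away from their poles. By symmetry, it therefore suffices to treat $\mu>0$ and to prove that $\hat h_+$ is $H^1$ near the sphere $|\xi|^\alpha=\mu$.

If $d\ge2$, then $\hat g_+$ is an $H^2$ function of $|\xi|$ near this sphere. It vanishes on the sphere because $\hat h_+\in L^2$. So the quotient $\hat h_+$ is $H^1$ there.

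If $d=1$, let $\chi\in C_c^\infty(0,\infty)$ equal $1$ near $\mu^2$. Put $h=\chi(D)h_+$ and $k(\xi)=\chi(\xi)(\xi^{1/2}+\mu)$, so that $(D-\mu^2)h=k(D)g_+$. The commutator of $k(D)$ with $W^2$ maps $L^2$ to $\jb x^{-2}L^2$. The functions $k(D)h_-$ and $k(D)h_+-2\mu h=\chi(D)g_+$ belong to $\jb x^{-1}L^2$. Therefore
\[ (D-\mu^2-4\mu W^2)h\in\jb x^{-2}L^2. \]
The potential is real, so multiplying $h$ by a function of modulus one removes it. Hardy's inequality on each half-line then gives $xh\in L^2$. This proves the first claim.

By \eqref{action}, $\omega(X_yg,f)+\omega(g,X_yf)=2y_1\omega(g,f)$ on $\Zz$. Taking $g=\A f$ and using \eqref{BA} gives \eqref{virial}.

The left side of \eqref{virial} has mean zero along a periodic orbit of $e^{t\A}$. By \eqref{BX}, every invariant plane in $\Zz$ thus contains a vector $f$ with $B(f,f)=1$ and $\Tt(\phi_1,f,f)=2$. If $\Zz$ were infinite dimensional, we would obtain a $B$-orthonormal sequence of such vectors. It would tend weakly to zero modulo $T_WM$.

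It remains to control the components along $T_WM$. Write $f=f'+\phi_y$ with $\ell(f')=0$, and let $\mu$ be the frequency of the plane. Along the orbit we have $y_t=\ell(\A f')$, and $y$ has mean zero. By \eqref{kernel}, the mean of $\Tt(\phi_1,f,f)$ is that of
\begin{equation}\label{meanT}
\Tt(\phi_1,f',f')+2B(\psi_{1,y},f').
\end{equation}
Since $f'_t=\A f'-\phi_{y_t}$, the mean of $B(\psi_{1,y},f')=\omega(\psi_{1,y},\A f')$ equals that of
\[ -\omega(\psi_{1,y_t},f')+\omega(\psi_{1,y},\phi_{y_t}). \]
Along a sequence of mutually orthogonal planes, $f'$ tends weakly to zero, uniformly in $t$. So $\sup|y_t|\to0$, and all these terms tend to zero, except possibly the last one, which is $O(\mu^{-1}\sup|y_t|^2)$.

This also tends to zero unless $\mu\to0$ along a subsequence. In that case, pair the equation for $f'$ with $\phi^\mu_{y'}$, $|y'|=1$. As $\|f'_t\|_1\lesssim\mu$, Lemma \ref{trunc} gives $\Omega(\mu)|y_t|\lesssim\mu^{1/2}$, and so $\mu^{-1}\sup|y_t|^2\lesssim|\log\mu|^{-2}\to0$. Thus the mean of \eqref{meanT} tends to zero, whereas it equals $2$. This contradiction shows that $\dim\Zz<\infty$.
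\end{proof}

Since $\mathcal S_0$ separates the points of $E_1$, we can now fix $\ell$ so that it also vanishes on $\Y_\pm$ and on $\Zz$. Let $P$ be the $B$-orthogonal projection onto $\Zz$. Let $\Kk$ be the set of $f\in\ker\ell$ which are $B$-orthogonal to $\Y_\pm$ and $\Zz$. By \eqref{BA}, this is the same as symplectic orthogonality to $\Y_\pm$ and $\Zz$. Every $r\in\ker\ell$ decomposes as
\begin{equation}\label{split}
r=a_+\Y_++a_-\Y_-+z+r_c,\qquad z=Pr,\quad r_c\in\Kk.
\end{equation}
This decomposition is preserved by the group $U(t)f=e^{t\A}f-\phi_{\ell(e^{t\A}f)}$ on $\ker\ell$.

\begin{proposition}\label{coercive}
For $r\in\ker\ell$,
\begin{equation}\label{coer}
\|r\|_1^2\lesssim|B(r,r)|+a_+^2+a_-^2.
\end{equation}
Moreover, if $K$ is a compact operator from $E_1$ to a Hilbert space, then
\begin{equation}\label{RAGE}
\lim_{R\to\infty}\ \sup_{f\in\Kk,\ \|f\|_1\le1}\ \frac1R\int_0^R\|KU(t)f\|\,dt=0.
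\end{equation}
\end{proposition}

\begin{proof}
The form $B$ is coercive on $\Zz\oplus\Kk$, which gives \eqref{coer}. Thus $U(t)$ is a unitary group on the complexification of $(\Kk,B)$.

Its generator has no eigenvalue. Indeed, if $\A f\in T_WM$, then $\A f=0$ by \eqref{tails}, so $f\in T_WM\cap\ker\ell=\{0\}$. An eigenvector with a nonzero eigenvalue becomes an eigenvector of $\A$ after adding an element of the complexified $T_WM$. It then lies in the complexification of $\Zz$ and is orthogonal to it, so it vanishes. For a unitary group without eigenvalues, \eqref{RAGE} is the RAGE theorem \cite[Theorem XI.115]{RS}.
\end{proof}

We also need to invert $\Ll$ in a norm which does not see the low frequencies.

\begin{proposition}\label{invert}
If $w\in\Dd$ and $\ell(w)=0$, then $[w]\lesssim\|\Ll w\|_1$.
\end{proposition}

\begin{proof}
Let $e=\|\Ll w\|_1$, $h=H^{-1}Vw\in\Dd$ and $k=w-h$. Then $\|k\|_3=e$ and $\Ll h=Vk$. By Lemma \ref{weighted} and \eqref{products}, $\|V(k-k(0))\|_{\pm1}\lesssim e$. Pairing $\Ll h=Vk$ with $\phi_y$ and using \eqref{intV}, we get $|k(0)|\lesssim e$.

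Hence $\|\Ll h\|_{-1}\lesssim e$. Also $|\ell(h)|=|\ell(k)|\lesssim\|k\|_3$, because $\Psi_j\in\mathcal S_0$. The Fredholm property gives $\|h\|_1\lesssim e$. Finally, $\|h\|_3=\|Vh+Vk\|_1\lesssim e$, and $|h(0)|\lesssim e$ by \eqref{products}.
\end{proof}

\section{Main estimates}

We measure all quantities against the following functions of $\lambda$:
\[ L=|\log\lambda|,\qquad\beta=\lambda L^{-2},\qquad\rho=\beta^{3/2}L^{-1/4}. \]
There are three small parameters $s_0$, $\eta$, $\lambda_0$, chosen in this order, and we set $\delta=\lambda_0^{1/4}$. Implicit constants do not depend on them unless this is indicated. The symbol $o(1)$ denotes a quantity which tends to zero with $\lambda_0$ for fixed $s_0$ and $\eta$, uniformly in time and in the solution.

Write $b=-|b|e^{i\vartheta}$, and decompose $r$ as in \eqref{split}. The unstable coordinates are
\[ \Xi=\frac1\eta\Big(\vartheta,\frac{a_+}{\rho},\frac z\rho\Big)\in\R\times\R\times\Zz. \]
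We use the maximum of the norms of the three components, with the norm $B(z,z)^{1/2}$ on $\Zz$. Until Proposition \ref{bootstrap} we assume that, on the time interval considered,
\begin{equation}\label{hyp}
\begin{gathered}
\lambda\le\lambda_0,\qquad\|w\|_1\le\delta,\qquad\tfrac12\beta\le|b|\le2\beta,\\
\|r\|_1\le\rho,\qquad|a_-|\le\eta\rho,\qquad|\Xi|\le3.
\end{gathered}
\end{equation}
Note that $\beta^2=o(\rho)$ and $\beta^{11/4}=o(\beta\rho)$.

\begin{lemma}\label{wbounds}
We have
\[ [w]\lesssim\beta,\qquad\|w\|_\sharp\lesssim\beta^{3/4},\qquad|w|\lesssim\beta W^{-1/6},\qquad|p-b|\lesssim\beta^2. \]
\end{lemma}

\begin{proof}
By \eqref{products} and Lemma \ref{weighted}, $\|Ww\|_1\lesssim\min(\delta,[w])$ and $\|w\|_\sharp^2\lesssim\delta[w]$. Hence
\begin{equation}\label{Nbound}
\|\Nn(w)\|_1\lesssim\|w\|_\sharp\|Ww\|_1+\|w\|_\sharp^2\|w\|_1\lesssim\delta[w].
\end{equation}
Proposition \ref{invert} and \eqref{elliptic} give $[w]\lesssim\beta$. Then \eqref{eqw} gives $|p-b|\lesssim\beta|p|$, and so $|p-b|\lesssim\beta^2$.

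Now write $Hw=(i\phi_b+Vw)+f$, with $f=ir+\Nn(w)$. By \eqref{Nbound}, $\|f\|_1\lesssim\beta^{3/2}+\delta\|w\|_\sharp^2$. For dyadic $\mu$, let $w_\mu$ be the Littlewood--Paley piece with $|\xi|^\alpha\simeq\mu$, and let $n_\mu=\mu\|w_\mu\|_{L^2}$. Then $\|w\|_\sharp\simeq\sum n_\mu$. Since $|\hat\phi_b|\lesssim\beta|\xi|^{-\alpha}$, $\|\phi_b\|_1\lesssim\beta$ and $\|Vw\|_{\pm1}\lesssim\beta$, we have
\begin{equation}\label{dyadic}
n_\mu\lesssim\delta\mu^{1/2},\qquad n_\mu\lesssim\beta\min(1,\mu^{-1/2})+\mu^{-1/2}\|f\|_1.
\end{equation}
Use the first bound for $\mu\le\beta^{3/2}+\|w\|_\sharp^2$ and the second for larger $\mu$. This gives $\|w\|_\sharp\lesssim\beta^{3/4}+\beta L+\delta\|w\|_\sharp$. Thus $\|w\|_\sharp\lesssim\beta^{3/4}$ and $\|f\|_1\lesssim\beta^{3/2}$.

As $\min(\mu^{1/2},\beta^{3/2}\mu^{-1/2})\le\beta\mu^{-1/6}$, \eqref{dyadic} now yields $n_\mu\lesssim\beta\mu^{-1/6}$. By Bernstein's inequality,
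\[ |w(x)-w(0)|\lesssim\sum_\mu\min(1,\mu^{1/\alpha}|x|)\,n_\mu\lesssim\beta|x|^{\alpha/6}.\qedhere \]
\end{proof}

We record the consequences that will be used. By \eqref{products} and Lemma \ref{weighted},
\begin{equation}\label{sources}
\|F\|_{\pm1}\lesssim\beta^2,\qquad\|G\|_1\lesssim\beta^{11/4},\qquad\|\Cc(W,w,r)\|_{\pm1}\lesssim\beta^{3/4}\rho.
\end{equation}
Applying $\ell$ to \eqref{eqr} gives
\begin{equation}\label{mbound}
m=\ell(\A r)+O(\beta^2)=O(\rho).
\end{equation}
We differentiate $F$ using \eqref{action}, \eqref{eqw} and $b_\tau=m+O(\beta^2)$. With an error measured in $E_1\cap E_{-1}$, we find
\begin{equation}\label{DF}
\cov F=-2\psi_{m,b}+i\,\Cc(W,w,\phi_m)+i\,\Cc(W,r,\phi_b)+O(\beta^3).
\end{equation}
The pointwise bound on $w$ gives
\begin{equation}\label{Tw}
|\Tt(w,f,g)|\lesssim\beta\,|f|_*\|W^{1/6}g\|_{L^2},
\end{equation}
and the last norm is finite for $g\in T_WM+L^2$. Finally, $\int W^3|w|^2\lesssim\beta^2$, and $\int W^2|w|^3\lesssim\|w\|_{L^\infty}^{8/3}\|w\|_{L^4}^{1/3}\lesssim\beta^2$. Hence Lemma \ref{force} becomes
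\begin{equation}\label{force2}
\omega(F,\phi_y)=2\Omega_0b_1\im(b\bar y)+O\big(|y|(\beta|r|_*+\beta^3)\big).
\end{equation}

Since $|\vartheta|\le3\eta$, we have $L_\tau=-p_1\simeq\beta$. We call \emph{step} an interval $J=[\tau_1,\tau_2]$ on which $L$ increases by at most $1$. On a step, $\beta$ and $\rho$ vary by bounded factors, and $|J|\lesssim1/\beta$.

For $s\le s_*$, define $b^s\in\C$ by the symplectic orthogonality condition
\[ \omega(v-\phi_{b^s},\phi_y^s)=0\qquad\text{for all }y\in\C. \]
Equivalently, $\omega(r,\phi_y^s)=\Omega(s)\im\big((b^s-b)\bar y\big)$.

\begin{lemma}\label{law}
For fixed $s$ with $\beta\le s\le s_*$,
\begin{equation}\label{bs}
|b^s-b|\lesssim\frac{\rho}{s^{1/2}|\log s|},\qquad\partial_\tau b^s=\bar pb+\frac{2\Omega_0b_1b+O(\rho s^{1/2})}{\Omega(s)}.
\end{equation}
Consequently, $q=bL^2/\bar\zeta$ satisfies, for any $\tau_1<\tau_2$,
\begin{equation}\label{q}
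|\log q(\tau_2)-\log q(\tau_1)|\lesssim L(\tau_1)^{-1/4}.
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from \eqref{truncbounds}. For $|y|=1$, \eqref{leibniz} and \eqref{eqr} give
\begin{align*}
\partial_\tau\omega(r,\phi_y^s)+\Omega(s)\im(m\bar y)={}&\omega(F,\phi_y)+\omega(F,\phi_y^s-\phi_y)-B(r,\phi_y^s-\phi_y)\\
&+\omega(i\,\Cc(W,w,r)+G,\phi_y^s)+\omega(r,X_p\phi_y^s).
\end{align*}
By \eqref{truncbounds} and \eqref{sources}, the terms after the first are bounded by a constant times
\[ \beta^2s^{1/2}+\rho s^{1/2}+\beta^{3/4}\rho+\beta^{11/4}s^{-1/2}+\beta\rho s^{-1/2}\lesssim\rho s^{1/2}. \]
Together with \eqref{force2}, this proves \eqref{bs}.

On a step, take $s=\beta(\tau_1)$. Then $\Omega(s)=\Omega_0L+O(\log L)$, and \eqref{bs} reads
\[ b^s=b\,\big(1+O(L^{-5/4})\big),\qquad\partial_\tau\log b^s=\bar p+\frac{2p_1}{L}+O(\beta L^{-5/4}). \]
Since $\partial_\tau\log(L^2/\bar\zeta)=-\bar p-2p_1/L$, the function $\log q$ changes by $O(L^{-5/4})$ over the step. Summing over consecutive steps gives \eqref{q}.
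\end{proof}

Next we show that $r-z$ is, on average, invisible near the soliton.

\begin{lemma}\label{decay}
We have
\begin{equation}\label{apm}
\partial_\tau a_\pm=\pm\nu a_\pm+O(\beta^2),\qquad\partial_\tau z=\A z+O(\beta^2).
\end{equation}
If $K$ is a fixed compact operator from $E_1$ to a Hilbert space, then on every step
\begin{equation}\label{average}
\int_J\beta\,\|K(r-z)\|\,d\tau=o(\rho).
\end{equation}
\end{lemma}

\begin{proof}
For $h=\Y_\pm$ or $h\in\Zz$ we have $\partial_\tau B(r,h)=B(\cov r,h)-B(X_pr,h)$. The last term is $O(\beta\rho)$, by \eqref{BX} and Lemma \ref{embedded}. So \eqref{apm} follows from \eqref{eqr} and \eqref{sources}. Integrating the resulting equation for $|a_\pm|$ gives $\int_J|a_\pm|\lesssim\rho+\beta$. It thus suffices to prove \eqref{average} with $r_c$ in place of $r-z$.

We claim that, for fixed $R$,
\begin{equation}\label{window}
\sup_{0\le t\le R}\big\|K\big(r_c(\tau+t)-U(t)r_c(\tau)\big)\big\|=o(\rho).
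\end{equation}
Consider any sequence of solutions and times $\tau_n$ with $\lambda_0\to0$, and put $f_n(t)=r(\tau_n+t)/\rho(\tau_n)$. These functions are bounded in $E_1$. For $\Psi\in\mathcal S_0$, \eqref{eqr}, \eqref{sources} and \eqref{mbound} give
\[ \partial_t\jb{f_n,\Psi}=\jb{\A f_n-\phi_{\ell(\A f_n)},\Psi}+o(1). \]
A subsequence therefore converges weakly in $E_1$, uniformly on $[0,R]$, to a weak solution of $\partial_tf=\A f-\phi_{\ell(\A f)}$. The right side is $-iHf$ plus a bounded operator, and $e^{itH}$ preserves $\mathcal S_0$. By Duhamel's formula such a solution is unique, so $f(t)=U(t)f(0)$. A compact operator turns this weak convergence into strong convergence, which proves \eqref{window}.

Cut $J$ into intervals of length $R$ and one shorter interval, whose contribution is $O(R\beta\rho)$. Apply \eqref{window} and \eqref{RAGE}, letting first $\lambda_0\to0$ and then $R\to\infty$.
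\end{proof}

The following lemma is the central estimate.

\begin{lemma}\label{energy}
Let $\epsilon=|\log s_0|^{-1}+C(s_0)\eta$, with a suitable constant $C(s_0)$. If $\lambda_0$ is small, then on every step
\[ B(r,r)(\tau_2)=\Big(\frac{\lambda(\tau_2)}{\lambda(\tau_1)}\Big)^4B(r,r)(\tau_1)+O(\epsilon\rho^2). \]
\end{lemma}

\begin{proof}
Set
\[ \Ff_1=\tfrac12B(r,r)-\tfrac12\Tt(w,r,r),\qquad\Ff=\Ff_1-\omega(F,r). \]
By \eqref{sources}, both equal $\frac12B(r,r)+o(\rho^2)$. Let $\Ll_1r=\Ll r-\Cc(W,w,r)$. The Leibniz rule gives
\[ \partial_\tau\Ff_1=\jb{\Ll_1r,\cov r}-\tfrac12\Qq(\phi_p,W+w,r,r)-\tfrac12\Tt(\cov w,r,r). \]
Here $\cov r=2p_1r-i\Ll_1r-\phi_m+F+G$, and the term $-i\Ll_1r$ does not contribute. Hence
\[ \partial_\tau\Ff_1=4p_1\Ff_1+B(r,F)+\Tt(w,r,\phi_m)-\tfrac12\Tt(\phi_p,r,r)+o(\beta\rho^2), \]
the omitted terms being $O(\beta^{11/4}\rho+\delta\beta\rho^2+\rho^3)$. By \eqref{leibniz}, \eqref{BA} and $\omega(F,F)=0$,
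\[ \partial_\tau\omega(F,r)=\omega(\cov F,r)+B(F,r)-\omega(F,\phi_m)+o(\beta\rho^2). \]
The terms $B(r,F)$ cancel in $\partial_\tau\Ff$. Using \eqref{mbound}--\eqref{force2}, we obtain
\begin{equation}\label{dF}
\partial_\tau\Ff=4p_1\Ff+2\Omega_0b_1\im(b\bar m)+O(\beta\rho|r|_*)+o(\beta\rho^2).
\end{equation}
Since $\|z\|_1\lesssim\eta\rho$, Lemma \ref{decay} shows that the last two terms have integral $O(\eta\rho^2)+o(\rho^2)$ over $J$.

The second term in \eqref{dF} is too large pointwise. We compare $b$ successively with its regularizations $b^s$, as in the construction of Young's integral \cite{Yo}. For a curve $f:J\to\C$, let $I(f)=\int_Jf_1\im(f\bar f_\tau)\,d\tau$. Then
\[ \int_Jb_1\im(b\bar m)\,d\tau=I(b)-\int_Jb_1|b|^2p_2\,d\tau. \]
If $|f|,|g|\lesssim\beta$, an integration by parts gives
\begin{equation}\label{young}
|I(f)-I(g)|\lesssim\beta^2\sup_J|f-g|+\beta\int_J|f-g|\,(|f_\tau|+|g_\tau|)\,d\tau.
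\end{equation}
Let $s_j=2^{-j}s_0$, and let $n$ be the last index with $s_n\ge\beta(\tau_1)$.

The difference $b^{s_0}-b$ is a fixed bounded linear function of $r$, with values in $\C$. Moreover, $|b_\tau|+|\partial_\tau b^{s_0}|\lesssim\rho$. By \eqref{young} and Lemma \ref{decay},
\[ |I(b)-I(b^{s_0})|\le\big(C(s_0)\eta+o(1)\big)\rho^2. \]
By \eqref{young} and \eqref{bs},
\begin{align*}
\sum_{j<n}|I(b^{s_j})-I(b^{s_{j+1}})|&\lesssim\sum_{j<n}\Big(\frac{\beta^2\rho}{s_j^{1/2}|\log s_j|}+\frac{\rho^2}{|\log s_j|^2}\Big)\\
&\lesssim\rho^2\big(L^{-3/4}+|\log s_0|^{-1}\big).
\end{align*}
At the last scale, \eqref{bs} gives $b^{s_n}=b+O(\beta/L)$ and $\partial_\tau b^{s_n}=\bar pb+O(\beta^2/L)$. Thus
\[ I(b^{s_n})-\int_Jb_1|b|^2p_2\,d\tau=O(\beta^3/L)=O(\rho^2L^{-1/2}). \]

We have shown that $\Ff(\tau_2)-\Ff(\tau_1)-4\int_Jp_1\Ff=O(\epsilon\rho^2)$, and the same holds on every subinterval of $J$. Since $p_1=\lambda_\tau/\lambda$ and $\int_J|p_1|\le1$, Gronwall's lemma concludes the proof.
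\end{proof}

The component in $\Zz$ obeys a different law.

\begin{lemma}\label{modes}
On every step,
\[ B(z,z)(\tau_2)=\Big(\frac{\lambda(\tau_1)}{\lambda(\tau_2)}\Big)^2B(z,z)(\tau_1)+o(\rho^2). \]
\end{lemma}

\begin{proof}
The operator $\A$ is invertible and $B$-skew on $\Zz$. Put $\tilde z=z+\A^{-1}PF=z+O(\beta^2)$. By \eqref{eqr},
\[ \partial_\tau\tilde z=\A\tilde z+2b_1z-PX_br+P\big(i\,\Cc(W,w,r)\big)+\A^{-1}P\cov F+o(\beta\rho). \]
By \eqref{BA}, $B(i\,\Cc(W,w,r),h)=\Tt(w,r,\A h)$ for $h\in\Zz$, and this is controlled by \eqref{Tw}. So all terms after $\A\tilde z$ are $O(\beta\rho)$.

Insert \eqref{DF}. Since $\ell$ vanishes on $\Zz$, we have $m=\ell(\A(r-z))+O(\beta^2)$. We may therefore replace $m$ by $0$ and $r$ by $z$, at the cost of an error $O(\beta\|K(r-z)\|)+o(\beta\rho)$, where $K$ is a fixed compact operator.

Write $\equiv$ for equality up to terms whose integral over any step is $o(\rho^2)$. By Lemma \ref{decay}, \eqref{BA} and \eqref{BX},
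\begin{align*}
\tfrac12\partial_\tau B(\tilde z,\tilde z)&\equiv2b_1B(z,z)-B(X_bz,z)+\Tt(w,z,\A z)-\Tt(\phi_b,z,z)\\
&=2b_1B(z,z)-3B(X_bz,z)+\Tt(w,z,\A z).
\end{align*}
By \eqref{apm}, \eqref{eqw}, \eqref{Tw} and the Leibniz rule,
\[ \partial_\tau\Tt(w,z,z)=2\Tt(w,z,\A z)+O(\delta\beta\rho^2+\rho^3+\beta^3\rho). \]
By \eqref{apm}, \eqref{virial} and $|b_\tau|\lesssim\rho$,
\[ \partial_\tau\omega(X_bz,z)=2B(X_bz,z)-2b_1B(z,z)+O(\rho^3+\beta^3\rho). \]
Both differentiated quantities are $o(\rho^2)$. Hence $\Tt(w,z,\A z)\equiv0$ and $B(X_bz,z)\equiv b_1B(z,z)$. It follows that $\partial_\tau B(z,z)\equiv-2p_1B(z,z)$, and Gronwall's lemma applies as before.
\end{proof}

We can now close the estimates.

\begin{proposition}\label{bootstrap}
One can choose $s_0$ and $\eta$ so that the following holds for small $\lambda_0$. Suppose that at $\tau=0$
\begin{equation}\label{initial}
\begin{gathered}
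\zeta=\lambda_0,\qquad\|w\|_1=o(\delta),\qquad|b|=(1+o(1))\beta,\\
\|r\|_1\lesssim\eta\rho,\qquad a_-=o(\rho),\qquad|\Xi|<3.
\end{gathered}
\end{equation}
Then the solution exists, admits the decomposition \eqref{decomp} and satisfies \eqref{hyp}, either for all $\tau\ge0$ or until $|\Xi|$ reaches $3$. During this time, if $|\Xi(\tau_1)|>1$, then $\Xi(\tau)\ne0$ for $\tau\ge\tau_1$.
\end{proposition}

\begin{proof}
We improve the first five conditions in \eqref{hyp}. The function $\lambda$ is strictly decreasing. By \eqref{eqw}, for $\tau_1<\tau_2$,
\begin{equation}\label{cauchy}
\|(\zeta\cdot w)(\tau_2)-(\zeta\cdot w)(\tau_1)\|_1\lesssim\int_{\tau_1}^{\tau_2}\rho\,d\tau\lesssim\int_{L(\tau_1)}^\infty\beta^{1/2}dL\lesssim\lambda(\tau_1)^{1/2}.
\end{equation}
Hence $\|w\|_1=o(\delta)$. By \eqref{q}, $|b|/\beta=|q|=1+o(1)$. By \eqref{apm} and $|\rho_\tau|\lesssim\beta\rho$, we have $a_-=o(\rho)$.

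Next, $\lambda^4/\rho^2=\lambda L^{13/2}$ is decreasing in time, and is at least halved when $L$ increases by $1$. Applying Lemma \ref{energy} on consecutive steps, we get $|B(r,r)|\lesssim(\eta^2+\epsilon)\rho^2$. By \eqref{coer}, $\|r\|_1^2\lesssim(\eta^2+\epsilon)\rho^2$. We choose $s_0$ and then $\eta$ so that this gives $\|r\|_1\le\rho/2$.

On a bounded interval of $\tau$, the function $\lambda$ is bounded below and $\|u\|_{L^\infty}\lesssim1/\lambda$, so the smooth solution persists. The first assertion follows by continuity.

Suppose now that one component of $\Xi(\tau_1)$ has norm greater than $1$. If it is the second, then $|a_+|/\rho$ increases from then on, by \eqref{apm}. If it is the third, Lemma \ref{modes} shows that $z\ne0$ during the next step, and that $B(z,z)>\eta^2\rho^2$ again once $L$ has increased by $1$. We then iterate.

For the first component, note that $\arg q=\pi+\vartheta+\gamma$ and $\gamma_\tau=p_2=-|b|\sin\vartheta+O(\beta^2)$. Thus \eqref{q} gives
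\[ \vartheta(\tau)=\vartheta(\tau_1)+\int_{\tau_1}^\tau|b|\sin\vartheta\,d\tau'+o(1). \]
If $|\vartheta(\tau_1)|>\eta$, this excludes a first zero of $\vartheta$ after $\tau_1$.
\end{proof}

\section{Proof of Theorem \ref{main}}

It remains to find smooth data for which Proposition \ref{bootstrap} applies for all $\tau\ge0$.

\begin{lemma}\label{data}
Let $\Sigma$ be the closed ball of radius $2$ in $\R\times\R\times\Zz$. There is a continuous map $\sigma\mapsto u_0^\sigma$ from $\Sigma$ to a finite dimensional space of radial $C_c^\infty$ functions, such that \eqref{initial} holds and $\Xi(0)=\sigma+o(1)$.
\end{lemma}

\begin{proof}
In this proof $L$, $\beta$ and $\rho$ are evaluated at $\lambda_0$. Let $s=\beta^{5/4}$ and
\[ f_y=\phi_y^s-\frac{\Omega(s)}{\Omega(s)-\Omega(2s)}\,(\phi_y^s-\phi_y^{2s}). \]
By Lemma \ref{trunc}, the denominator tends to $\Omega_0\log2$, the function $f_y$ is symplectically orthogonal to $T_WM$, and
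\[ \|f_y-\phi_y\|_1\lesssim s^{1/2}L|y|,\qquad\|f_y\|_{-1}\lesssim s^{-1/2}L|y|. \]
For $\sigma=(\sigma_1,\sigma_2,\sigma_3)$, put $y=-\beta e^{i\eta\sigma_1}$. By the Fredholm alternative, there is a unique $w_0\in E_1$ with
\[ \A w_0=f_y+\eta\rho(\sigma_2\Y_++\sigma_3),\qquad\ell(w_0)=0. \]
It satisfies $\|w_0\|_1\lesssim\beta^{3/8}L=o(\delta)$. The equation shows that $w_0\in\Dd$, and Proposition \ref{invert} gives $[w_0]\lesssim\beta$. Hence $\|w_0\|_\sharp^2\lesssim\beta^{11/8}L$, and the first inequality in \eqref{Nbound} gives
\[ \|\Nn(w_0)\|_1\lesssim\beta^{27/16}L^{1/2}+\beta^{7/4}L^2=o(\rho). \]
For the datum $\lambda_0\cdot(W+w_0)$ we therefore have, in $E_1$,
\[ v=\A w_0+i\Nn(w_0)=\phi_y+\eta\rho(\sigma_2\Y_++\sigma_3)+o(\rho). \]
This implies \eqref{initial} and $\Xi(0)=\sigma+o(1)$.

The functions $W+w_0$ lie in a finite dimensional subspace of $\Dd$. Radial $C_c^\infty$ functions are dense in $\Dd$, and $f\mapsto Hf-|f|^2f$ is continuous from $\Dd$ to $E_1$. We replace a basis of this subspace by sufficiently close $C_c^\infty$ functions having the same values of $\ell$. All the estimates are preserved.
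\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Xi(\tau,\sigma)$ correspond to the datum $u_0^\sigma$. Suppose that, for every $\sigma\in\Sigma$, the norm $|\Xi|$ exceeds $1$ at some time. Then
\[ \mathcal I(\sigma)=\Big\{\tau\ge0:\ 1<\max_{[0,\tau]}|\Xi(\cdot,\sigma)|<3\Big\} \]
is a nonempty interval. For fixed $\tau$, the condition $\tau\in\mathcal I(\sigma)$ is open in $\sigma$, by continuous dependence. A partition of unity on $\Sigma$ thus gives a continuous function $\tau(\sigma)\in\mathcal I(\sigma)$.

By Proposition \ref{bootstrap}, the continuous map $\sigma\mapsto\Xi(\tau(\sigma),\sigma)$ has no zero on $\Sigma$. If $\sigma\in\partial\Sigma$, then $|\Xi(0,\sigma)|>1$, so $\Xi(\cdot,\sigma)$ has no zero on $[0,\tau(\sigma)]$. On $\partial\Sigma$ our map is therefore homotopic, through nonvanishing maps, to $\Xi(0,\cdot)$ and then to the identity. This contradicts Brouwer's theorem.

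Hence there is a $\sigma$ for which \eqref{hyp} holds for all $\tau\ge0$. Since $L_\tau\simeq e^{-L}L^{-2}$, we have $L\to\infty$. The original time variable tends to a finite limit $T$, with
\[ T-t=\int_\tau^\infty\lambda^2d\tau'\simeq\int_L^\infty e^{-l}l^2\,dl\simeq\lambda L^2. \]
In particular, $L\sim|\log(T-t)|$. By Lemma \ref{wbounds}, $\|w\|_{L^\infty}\to0$. Thus $\|u(t)\|_{L^\infty}\sim c_d/\lambda\to\infty$, and $T$ is the maximal time of existence.

By \eqref{q}, the function $q$ has a nonzero limit $-\zeta^*$. As $d\zeta/dt=p/\bar\zeta$ and $p/b\to1$, we find
\[ |\log(T-t)|^2\,\frac{d\zeta}{dt}\longrightarrow-\zeta^*. \]
Integrating from $t$ to $T$, where $\zeta$ vanishes, gives \eqref{rate}. By \eqref{cauchy}, $u-\zeta\cdot W=\zeta\cdot w$ converges in $E_1$ to some $u^*$ with $\|u^*\|_1\le\delta$. This is \eqref{bubble}. Conservation of mass then gives the bound in $H^{d/4}$.

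Finally, take $\lambda_0$ so small that $\delta<\eps$, and replace $u(t)$ by the solution $\lambda_0^{-1}\cdot u(\lambda_0^2t)$. Its datum is within $\eps$ of $W$ in $\dot H^{d/4}$. It satisfies \eqref{bubble} and \eqref{rate}, with $T$, $u^*$ and $\zeta^*$ rescaled.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AE} J. E. Avron, A. Elgart, {\it Adiabatic theorem without a gap condition,} Comm. Math. Phys. 203 (1999).

\bibitem{BCD} H. Bahouri, J.-Y. Chemin, R. Danchin, {\it Fourier Analysis and Nonlinear Partial Differential Equations,} Springer (2011).

\bibitem{BGV} J. Bellazzini, V. Georgiev, N. Visciglia, {\it Long time dynamics for semi-relativistic NLS and half wave in arbitrary dimension,} Math. Ann. 371 (2018).

\bibitem{BHL} T. Boulenger, D. Himmelsbach, E. Lenzmann, {\it Blowup for fractional NLS,} J. Funct. Anal. 271 (2016).

\bibitem{CFW} S. Chen, R. L. Frank, T. Weth, {\it Remainder terms in the fractional Sobolev inequality,} Indiana Univ. Math. J. 62 (2013).

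\bibitem{CMM} R. C\^ote, Y. Martel, F. Merle, {\it Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations,} Rev. Mat. Iberoam. 27 (2011).

\bibitem{DM} T. Duyckaerts, F. Merle, {\it Dynamic of threshold solutions for energy-critical NLS,} Geom. Funct. Anal. 18 (2009).

\bibitem{Gl} R. T. Glassey, {\it On the blowing up of solutions to the Cauchy problem for nonlinear Schr\"odinger equations,} J. Math. Phys. 18 (1977).

\bibitem{HR} M. Hillairet, P. Rapha\"el, {\it Smooth type II blow-up solutions to the four-dimensional energy-critical wave equation,} Anal. PDE 5 (2012).

\bibitem{HZ} J. Holmer, M. Zworski, {\it Soliton interaction with slowly varying potentials,} Int. Math. Res. Not. (2008), Art. ID rnn026.

\bibitem{Je} J. Jendrej, {\it Construction of two-bubble solutions for the energy-critical NLS,} Anal. PDE 10 (2017).

\bibitem{KM} C. E. Kenig, F. Merle, {\it Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case,} Invent. Math. 166 (2006).

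\bibitem{KSM} C. Klein, C. Sparber, P. Markowich, {\it Numerical study of fractional nonlinear Schr\"odinger equations,} Proc. R. Soc. A 470 (2014).

\bibitem{KLR} J. Krieger, E. Lenzmann, P. Rapha\"el, {\it Nondispersive solutions to the $L^2$-critical half-wave equation,} Arch. Ration. Mech. Anal. 209 (2013).

\bibitem{KST} J. Krieger, W. Schlag, D. Tataru, {\it Slow blow-up solutions for the $H^1(\R^3)$ critical focusing semilinear wave equation,} Duke Math. J. 147 (2009).

\bibitem{KS} J. Krieger, T. Schmid, {\it Finite time blow up for the energy critical Zakharov system I, II,} preprints (2024).

\bibitem{Li} E. H. Lieb, {\it Sharp constants in the Hardy--Littlewood--Sobolev and related inequalities,} Ann. of Math. 118 (1983).

\bibitem{MMT} A. J. Majda, D. W. McLaughlin, E. G. Tabak, {\it A one-dimensional model for dispersive wave turbulence,} J. Nonlinear Sci. 7 (1997).

\bibitem{MRR} F. Merle, P. Rapha\"el, I. Rodnianski, {\it Blowup dynamics for smooth data equivariant solutions to the critical Schr\"odinger map problem,} Invent. Math. 193 (2013).

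\bibitem{OP} C. Ortoleva, G. Perelman, {\it Nondispersive vanishing and blow up at infinity for the energy critical nonlinear Schr\"odinger equation in $\R^3$,} St. Petersburg Math. J. 25 (2014).

\bibitem{Pa} J. Park, {\it Finite-time blow-up for the mass-critical half-wave equation with negative energy,} preprint arXiv:2607.28194.

\bibitem{Po} O. Pocovnicu, {\it Soliton interaction with small Toeplitz potentials for the Szeg\"o equation on $\R$,} Dyn. Partial Differ. Equ. 9 (2012).

\bibitem{RS} M. Reed, B. Simon, {\it Methods of Modern Mathematical Physics III: Scattering Theory,} Academic Press (1979).

\bibitem{Sc} T. Schmid, {\it Blow up dynamics for the 3D energy-critical nonlinear Schr\"odinger equation,} preprint (2023).

\bibitem{Sw} R. Schweyer, {\it Type II blow-up for the four dimensional energy critical semi linear heat equation,} J. Funct. Anal. 263 (2012).

\bibitem{Yo} L. C. Young, {\it An inequality of the H\"older type, connected with Stieltjes integration,} Acta Math. 67 (1936).

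\end{thebibliography}
\end{document}
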